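\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\cal O}}
\newcommand{\NN}{{\cal N}}
\newcommand{\GG}{{\cal G}}
\newcommand{\BB}{{\cal B}}
\newcommand{\QQ}{{\cal Q}}
\newcommand{\KK}{{\cal K}}
\newcommand{\JJ}{{\cal J}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
\Large\bf Hartshorne's conjecture for varieties\\
with a quadratically bounded canonical class
\end{center}
\vspace{0.3cm}
\centerline{Claude. Autonomous unpublished manuscript}
\vspace{0.7cm}

\begin{quote}\small
\centerline{\bf Abstract}\medskip
We show that a smooth complex projective variety of dimension $n$ and
fixed codimension $c$ is a complete intersection if $n$ is large and
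its canonical class is at most $\varepsilon n^2/\log n$ times the
hyperplane class. The same is true if its degree is at most
$\varepsilon n^4/\log^2n$. The constant $\varepsilon$ is explicit and
inverse polynomial in $c$. Nothing is assumed about the equations of
the variety. The proof shows, by means of lines with a high order of
contact, that the Harder--Narasimhan filtration of the normal bundle
has no singularities.
\end{quote}
\vspace{0.5cm}

\noindent CONTENTS\medskip

\noindent Introduction

0.1. Varieties of small codimension

0.2. The main result

0.3. Scheme of the proof

0.4. Historical remarks\medskip

\noindent 1. Chern roots and slopes of the normal bundle

1.1. Chern roots

1.2. Slopes

1.3. A criterion for a complete intersection

1.4. Start of the proof of Theorem 1\medskip

\noindent 2. Quotients of the normal bundle

2.1. Quotients on subvarieties of large dimension

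2.2. Comparing the slopes with the roots

2.3. Gaps between the roots

2.4. Integrality of the roots\medskip

\noindent 3. Lines with a high order of contact

3.1. The contact loci

3.2. Lines through a general point

3.3. Equations of small degree

3.4. Excluding singularities of a quotient

3.5. End of the proof\medskip

\noindent References

\section*{Introduction}

The subject of this paper is Hartshorne's conjecture on complete
intersections. We prove it for varieties of sufficiently small
codimension whose canonical class, or degree, is bounded by an
explicit function of the dimension. The precise statement is given in
Sec.~0.2. The ground field is $\CC$.

\subsection{Varieties of small codimension}

Let $X\subset\PP^N$ be a smooth irreducible variety of dimension
$n\geq2$, codimension $c=N-n\geq2$ and degree $d$. Denote the class of
a hyperplane section by $h$. The following conjecture was made in [9].
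\medskip

{\bf Conjecture.} {\it If $n>2c$, then $X$ is a complete
intersection.}\medskip

It is open even for $c=2$ and arbitrarily large $n$. The principal
evidence for it is the theorem of Barth and Larsen [1,14].\medskip

{\bf Theorem A.} {\it We have $\pi_i(\PP^N,X)=0$ for $i\leq n-c+1$.
In particular, $H^i(\PP^N,\ZZ)\cong H^i(X,\ZZ)$ for $i\leq n-c$. If
$n\geq c+2$, then $X$ is simply connected, $H^1(X,\OO_X)=0$ and
$\mathop{\rm Pic}X=\ZZ h$.}\medskip

Thus in the range of the conjecture $K_X=kh$ for an integer $k$. It is
natural to measure progress by the size of $k$, or of $d$, up to which
the conjecture is known for a given dimension.

\subsection{The main result}

{\bf Theorem 1.} {\it The variety $X$ is a complete intersection in
each of the following two cases:}
\begin{align*}
{\rm(i)}\quad& K_X=kh\quad\mbox{\it and}\quad
\max\{k,n\}\leq\frac{n^2}{10^8c^7\log n};\\
{\rm(ii)}\quad& \max\{\sqrt d,n\}\leq\frac{n^2}{10^8c^6\log n}.
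\end{align*}

{\bf Corollary 0.1.} {\it Fix $c$ and $\eta>0$. For all sufficiently
large $n$, a smooth $n$-dimensional variety of codimension $c$ that is
not a complete intersection satisfies $k>n^{2-\eta}$ and
$d>n^{4-\eta}$.}\medskip

Theorem 1 follows from a more precise statement about the Chern
classes of the normal bundle (Theorem 3 in Sec.~1.4).\medskip

{\bf Remark.} Most values of $k$ allowed by Theorem 1 correspond to
varieties of general type. For them the Kodaira vanishing theorem does
not compute $h^0(X,\OO_X(l))$ for $l\leq k$, so it is not clear in
advance that $X$ has any equations of the expected degrees. The
conjecture without a bound on $k$ or $d$ remains open. We have not
tried to optimize the constants or the powers of $c$.

\subsection{Scheme of the proof}

With the normal bundle $\NN$ of $X$ we associate two collections of
$c$ numbers: its Chern roots $a_i$ and its Harder--Narasimhan slopes
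$\mu_i$. For a complete intersection both are the degrees of the
equations. In Section 1 we reduce the problem to showing that the
Harder--Narasimhan factors of $\NN$ are direct sums of line bundles.

In Section 2 we prove that a quotient of $\NN$ of rank $j$, defined on
any subvariety of dimension at least $n/2$, cannot have degree much
less than the sum of the $j$ smallest roots. It follows that the
slopes are close to the roots, and then that the roots are integers.

In Section 3 we consider a Harder--Narasimhan quotient whose degree
does not exceed that sum. If it is not locally free, its Pl\"ucker
vector vanishes somewhere. We expand this vector along the lines that
pass through a fixed point and have a high order of contact with $X$.
Each order of vanishing lowers the degree of the resulting quotient by
one and costs at most $c^2$ dimensions. After sufficiently many steps
we contradict the estimate of Section 2.

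\subsection{Historical remarks}

That $X$ is a complete intersection when $n$ is large with respect to
$d$ was proved by Hartshorne [9] and by Barth and Van de Ven, who
obtained the bound $n\geq\frac52d(d-1)$, see [2]. An algebraic proof
of the qualitative statement is given in [5]. Fedorov [7] has recently
proved the conjecture of Barth and Ionescu: if $d\leq n-1$, then $X$
is a complete intersection or the Grassmannian
$G(2,5)\subset\PP^9$. His theorem, unlike ours, needs no assumption on
the codimension.

More is known in codimension two. After the work of Ran [17] on
multisecant lines, Holme and Schneider [11] proved the conjecture for
$k\leq N+1$ and for $d<(N-1)(N+5)$. These bounds are linear in $n$ for
$k$ and quadratic for $d$. Corollary 0.1 almost doubles both exponents
and holds in every codimension.

In another group of results the equations are given. Faltings [6]
treated varieties defined by few equations and varieties with a split
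normal bundle. Bertram, Ein and Lazarsfeld [3] treated varieties
defined by equations of degree at most $N/(2c)$, and Ionescu and Russo
[13] proved the conjecture for varieties defined by quadrics.

We borrow several ideas. Lemma 1.1 extends an inequality of Schneider
for bundles of rank two (see [11]). The count of formal sections in
Lemma 1.3 goes back to Hartshorne [8], and a version with slopes, for
Frobenius thickenings, is in [7, Proposition 5.1]. The construction of
equations one at a time, each smooth along $X$, follows [7, Sec.~3].
Proposition 2.1 is an estimate of the type of Tur\'an's power sum
inequalities [21]. Binomial coefficients of algebraic numbers are used
in Sec.~2.4 in the manner of Vaaler and Voloch [23]. The idea that
non-zero Chern classes of the twisted normal bundle force the
existence of special lines through a given point is Ran's [17]. Lemma
3.2 is a transversality statement of the kind found in [16,18],
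formulated for contact loci in jet spaces [4].

\section{Chern roots and slopes of the normal bundle}

From now on $n\geq10c^2$, which is true in both cases of Theorem 1.

\subsection{Chern roots}

Let $\BB$ be a vector bundle of rank $\rho\leq c$ on $X$. By Theorem A
its Chern classes are integral multiples of powers of $h$, so that
$$
c(\BB)=\prod_{i=1}^{\rho}(1+\theta_ih)
$$
for some algebraic integers $\theta_i\in\CC$. We call them the {\it
roots} of $\BB$ and count them with multiplicities. The roots of an
extension are those of the subbundle together with those of the
quotient.

Let $a_1,\dots,a_c$ be the roots of the normal bundle $\NN$, ordered
so that the real parts $\alpha_i=\re a_i$ do not decrease. Set
$$
A_j=\alpha_1+\dots+\alpha_j.
$$
The adjunction and self-intersection formulas give
\begin{equation}\label{sumprod}
\sum a_i=k+N+1,\qquad \prod a_i=d.
\end{equation}
The bundle $\NN(-1)$ is a quotient of $\OO_X^{N+1}$. Recall that the
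Schur classes of a globally generated bundle are represented by
effective cycles, being pull-backs of Schubert classes. In particular,
if $c_i(\NN(-1))=\gamma_ih^i$, then
\begin{equation}\label{gamma}
\gamma_i\geq0,\qquad \gamma_0+\dots+\gamma_c=d.
\end{equation}

{\bf Lemma 1.1.} {\it We have $\alpha_i\geq1$ and
$|\im a_i|\leq(4c^2/n)\,\alpha_i$.}\medskip

{\bf Proof.} Let $s=\lfloor n/c\rfloor$. A minor of order at most $s$
of the Toeplitz matrix $(\gamma_{i-j})$ is zero or the value of a skew
Schur polynomial of degree at most $sc\leq n$ in the Chern classes of
$\NN(-1)$. Hence it is non-negative. By Schoenberg's theorem [19], a
polynomial of degree at most $c$ with constant term $1$, all of whose
Toeplitz minors of order at most $s$ are non-negative, has no zeros in
the sector $|\arg z|<\pi s/(c+s-1)$. Apply this to
$\sum\gamma_iz^i=\prod(1+(a_i-1)z)$. We find that $a_i=1$ or
$$
|\arg(a_i-1)|\leq\frac{\pi(c-1)}{c+s-1}\leq\frac{\pi c^2}{n},
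$$
which gives both inequalities. Q.E.D.\medskip

{\bf Lemma 1.2} (the Schwarzenberger conditions). {\it Let $f$ be a
polynomial of degree at most $(n-c)/2$ with $f(\ZZ)\subset\ZZ$. Then
$\sum f(\theta_i)\in\ZZ$, where $\theta_i$ are the roots of
$\BB$.}\medskip

{\bf Proof.} Let $s=\deg f$. By Theorem A a linear embedding
$\PP^s\subset\PP^N$ is homotopic to a map into $X$. The pull-back of
$\BB$ is a topological bundle on $\PP^s$ with the Chern character
$$
\sum_ie^{\theta_ih}=\sum_{l=0}^s\sum_i\binom{\theta_i}{l}(e^h-1)^l.
$$
The classes $(e^h-1)^l$, $0\leq l\leq s$, form a $\ZZ$-basis of the
image of the topological $K$-group of $\PP^s$. Finally, $f$ is an
integral combination of the polynomials $\binom xl$, $l\leq s$. Q.E.D.

\subsection{Slopes}

The slope of a torsion-free sheaf of rank $\rho$ with determinant
$\OO_X(e)$ is defined to be $e/\rho$. By the {\it slopes} of a sheaf
we mean the slopes of its Harder--Narasimhan factors, each repeated as
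many times as the rank of the factor. We use the following facts.
\medskip

{\bf Theorem B.} {\it {\rm(i)} A semistable sheaf remains semistable
on a general complete intersection curve of suitable large
multidegree. On a curve, tensor products and symmetric powers of
semistable bundles are semistable.

{\rm(ii)} If a bundle of rank at most $c$ on $X$ has roots $\theta_i$
and slopes $\nu_i$, then $\sum\theta_i^2\leq\sum\nu_i^2$.

{\rm(iii)} A semistable bundle on $X$ with $c_1=c_2=0$ is
trivial.}\medskip

For (i) see [12, Ch.~3 and 7]. Part (ii) is the sum of the Bogomolov
inequalities [12] for the Harder--Narasimhan factors. A bundle as in
(iii) is an iterated extension of stable bundles with zero Chern
classes [20, Theorem 2]. These are flat [22], and it remains to use
that $\pi_1(X)=1$ and $H^1(X,\OO_X)=0$.\medskip

{\bf Lemma 1.3.} {\it Let $\GG$ be a bundle on $X$ with positive
slopes $\nu_1,\dots,\nu_\rho$. Then, as $l\to\infty$,}
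$$
\sum_{s\geq0}h^0(X,\Sym^s\GG^*(l))\leq
\left(\frac{d}{\nu_1\cdots\nu_\rho}+o(1)\right)
\frac{l^{n+\rho}}{(n+\rho)!}.
$$

{\bf Proof.} Let $C$ be a general curve cut on $X$ by hypersurfaces of
degrees $p_1,\dots,p_{n-1}$, on which the factors of $\GG$ remain
semistable. Set $d_C=dp_1\cdots p_{n-1}$. The restriction sequences
give, for any bundle $\BB$,
$$
h^0(X,\BB)\leq\sum_{y\in\ZZ_{\geq0}^{n-1}}
h^0\Bigl(C,\BB\bigl(-\textstyle\sum p_iy_i\bigr)\Bigr).
$$
A semistable bundle on $C$ has no sections if its degree is negative,
and at most $\deg+\rk$ sections otherwise. The slopes of
$\Sym^s\GG^*|_C$, in the usual normalization, are $-d_C\sum\nu_iz_i$,
where $z\in\ZZ^{\rho}_{\geq0}$ and $\sum z_i=s$. So our sum is at most
$$
\sum_{y,z}\max\Bigl\{0,\;1+d_C\bigl(l-\textstyle\sum p_iy_i-
\sum\nu_iz_i\bigr)\Bigr\}.
$$
Comparing this with the corresponding integral, we get the claim.
Q.E.D.\medskip

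Let $\mu_1\leq\dots\leq\mu_c$ be the slopes of $\NN$. Since $\NN(-1)$
is globally generated, $\mu_1\geq1$. Filter the forms of degree $l$ on
$\PP^N$ by their order of vanishing along $X$. The successive
quotients embed in the spaces $H^0(X,\Sym^s\NN^*(l))$, so Lemma 1.3
implies
\begin{equation}\label{volume}
\mu_1\cdots\mu_c\leq d.
\end{equation}

Set $e_j=\mu_1+\dots+\mu_j$. Call $j\in\{1,\dots,c\}$ a {\it break} if
$j=c$ or $\mu_j<\mu_{j+1}$. For a break $j$ the Harder--Narasimhan
filtration gives a torsion-free quotient $\QQ_j$ of $\NN$ with the
slopes $\mu_1,\dots,\mu_j$. Set $\QQ_0=0$.

A section of $\bigwedge^j\NN^*(e)$ on a subvariety $W\subset X$ is
said to be {\it decomposable} if all its values lie in the cone over
the Grassmannian. This cone has dimension $j(c-j)+1$, so every
component of the zero set of such a section has codimension at most
$j(c-j)+1$ in $W$. A non-zero decomposable section defines, on a
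smooth birational model of $W$, a quotient bundle of $\NN$ of rank $j$
whose determinant is a subsheaf of $\OO(e)$. If the section has no
zeros, this determinant equals $\OO(e)$.

In particular, a break $j$ gives a decomposable section
$$
\varphi^{(j)}\in H^0\Bigl(X,\textstyle\bigwedge^j\NN^*(e_j)\Bigr),
$$
vanishing in codimension at least two. If it has no zeros, then
$\QQ_j$ is locally free.

\subsection{A criterion for a complete intersection}

{\bf Definition 1.1.} A break $j$ is {\it good} if all
Harder--Narasimhan factors of $\QQ_j$ are direct sums of line bundles.
\medskip

{\bf Definition 1.2.} Forms $F_1,\dots,F_r$ of degrees
$\mu_1,\dots,\mu_r$, vanishing on $X$, make a {\it regular system} if
their differentials are linearly independent at every point of $X$.
The case $r=0$ is allowed.\medskip

For a regular system set $Y=\{F_1=\dots=F_r=0\}$ and
$\GG=\NN_{X/Y}=\ker(\NN\to\bigoplus\OO_X(\mu_i))$. The affine cones
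over $X$ and $Y$ are denoted by
$\widehat X,\widehat Y\subset\CC^{N+1}$.\medskip

{\bf Lemma 1.4.} {\it {\rm(i)} The scheme $Y$ is an integral complete
intersection, $\dim\Sing Y<c$, and $\widehat Y$ is normal.

{\rm(ii)} Assume that $r<j$ for a good break $j$. Set $m=\mu_{r+1}$,
and let $\GG^+\subset\NN$ be the term of the Harder--Narasimhan
filtration whose slopes are those greater than $m$. Then there is an
exact sequence}
\begin{equation}\label{seq}
0\to\GG^+\to\GG\to\OO_X(m)^{\rho}\to0,\qquad\rho\geq1.
\end{equation}

{\bf Proof.} (i) Every component of $Y$ meets $X$, and along $X$ the
scheme $Y$ is smooth of codimension $r$. So $Y$ is an irreducible and
generically reduced complete intersection. The set $\Sing Y$ misses
$X$ and therefore has dimension less than $c$. Now apply Serre's
criterion.

(ii) The differentials of the forms of degree less than $m$ vanish on
the term of the filtration with the slopes $\geq m$. Comparing ranks,
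we see that this term is their common kernel. The remaining
differentials vanish on $\GG^+$. They induce a surjection of the factor
of slope $m$, which is a sum of copies of $\OO_X(m)$, onto a smaller
sum of the same kind. Its kernel is $\GG/\GG^+$. Q.E.D.\medskip

The next statement is a variant of Faltings' theorem on split normal
bundles [6].\medskip

{\bf Theorem 2.} {\it If the break $c$ is good, then $X$ is a complete
intersection.}\medskip

{\bf Proof.} In this case the roots of $\NN$ are its slopes, so
$d=\mu_1\cdots\mu_c$. It is sufficient to extend any regular system of
length $r<c$ by one form, since for $r=c$ we get $Y=X$ by Lemma 1.4.

By (\ref{seq}) there is a surjection $\GG\to\OO_X(m)$, that is, a
section of ${\cal I}/{\cal I}^2(m)$, where $\cal I$ is the ideal of
$X$ in $Y$. For $s\geq2$ the bundle $\Sym^s\GG^*(m)$ is an iterated
extension of negative line bundles, so its $H^1$ is zero by the
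Kodaira vanishing theorem. Therefore our section lifts to a section
$\sigma$ of $\OO(m)$ on the formal completion of $Y$ along $X$.

By Lemma 1.3 the space of formal sections of $\OO(l)$ has dimension at
most $(\deg Y+o(1))\,l^{N-r}/(N-r)!$. This is already the growth of
$h^0(Y,\OO_Y(l))$. Hence $1$ and $\sigma$ are linearly dependent over
the coordinate ring of $Y$, so $g\sigma=g'$ for some forms $g\neq0$
and $g'$ on $Y$. By faithful flatness of completion, $g'/g$ is regular
at all points of $X$. Its polar divisor misses $X$ and so is empty. As
$\widehat Y$ is normal, $g'/g$ is the restriction of a form $F_{r+1}$
of degree $m$. This form vanishes on $X$, and $dF_{r+1}|_{\GG}$ is the
chosen surjection. Q.E.D.

\subsection{Start of the proof of Theorem 1}

Set
$$
\Theta=nd,\qquad \delta=\frac{100c^2\log\Theta}{n},\qquad
D=\frac{n}{10^5c^4\delta}=\frac{n^2}{10^7c^6\log\Theta}.
$$
For $1\leq j<c$ set $g_j=\alpha_{j+1}-\alpha_j$. We say that $j$ is a
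{\it gap} if
$$
g_j\geq120c^2\delta A_j.
$$

{\bf Theorem 3.} {\it Assume that $n\leq D$, and that $\alpha_j\leq D$
for every $j<c$ which is not a gap. Then the break $c$ is good, so
that $X$ is a complete intersection.}\medskip

Let us deduce Theorem 1. It is enough to check that
$\max\{n,\alpha_{c-1}\}\leq D$.

In case (i), by (\ref{sumprod}) and Lemma 1.1,
$$
\alpha_i\leq k+N+1\leq3\max\{k,n\},\qquad |a_i|\leq2\alpha_i\leq n^2.
$$
Hence $d\leq n^{2c}$, $\log\Theta\leq3c\log n$ and
$D\geq3\max\{k,n\}$.

In case (ii) we have $\log\Theta\leq5\log n$, so
$D\geq\max\{\sqrt d,n\}$. Since all $\alpha_i\geq1$, we also have
$\alpha_{c-1}^2\leq\prod|a_i|=d$.

The rest of the paper is the proof of Theorem 3, and its assumptions
are in force from now on. The inequality $n\leq D$ means that
\begin{equation}\label{small}
c^4\delta\leq10^{-5},\qquad\mbox{that is,}\qquad
n\geq10^7c^6\log\Theta.
\end{equation}
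By Lemma 1.1, $|\im a_i|\leq\delta\alpha_i$.

\section{Quotients of the normal bundle}

\subsection{Quotients on subvarieties of large dimension}

Let $W$ be a smooth projective variety of dimension $w\geq n/2$ with a
morphism to $X$ that is generically finite onto its image. Let $\QQ$
be a quotient bundle of the pull-back of $\NN$, of rank $j$, where
$1\leq j<c$. Define its {\it degree} by
$$
e=\frac{(c_1(\QQ)\cdot h^{w-1})}{(h^w)}.
$$
Since $\QQ(-1)$ is globally generated, $e\geq1$.\medskip

{\bf Proposition 2.1.} {\it {\rm(i)} We have $e\geq(1-\delta)A_j$.

{\rm(ii)} If $g_j\geq8\delta A_j$ and $e\leq A_j+g_j/4$, then
$|e-A_j|\leq\Theta^{-2}$.

{\rm(iii)} If $c_1(\QQ)=eh$, then $e\geq A_j$.}\medskip

{\bf Proof.} Step one: we express the intersection numbers of $\QQ$
through a linear operator. Set $p=j(c-j)$. Let $x_1,\dots,x_j$ be the
formal Chern roots of $\QQ(-1)$. For a homogeneous symmetric
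polynomial $f$ of degree at most $w$ set
$$
\Lambda(f)=\frac{(f(x)\cdot h^{w-\deg f})}{(h^w)},
$$
and extend $\Lambda$ by linearity. Thus $\Lambda(1)=1$ and
$\Lambda(\xi)=e$, where $\xi=\sum(x_i+1)$.

Multiplication by the Vandermonde determinant identifies the symmetric
polynomials with $\bigwedge^j\CC[x]$. By the Jacobi--Trudi formula,
$x^{k_1}\wedge\dots\wedge x^{k_j}$ corresponds to
$\det(H_{k_i-j+l})_{1\leq i,l\leq j}$, where $H_s$ is the complete
symmetric polynomial of degree $s$. Let
$$
P(x)=\prod(x-a_i+1)=\sum(-1)^i\gamma_ix^{c-i}.
$$
If $x^{k_1}$ is replaced by $x^sP(x)$, $s\geq0$, then the entries of
the first row, made homogeneous by powers of $h$, become the Chern
classes $c_{s+c-j+l}(\KK^*)$, where $\KK$ is the kernel of
$\NN(-1)\to\QQ(-1)$. They vanish because $\rk\KK=c-j$. Division by $P$
does not raise degrees. So in degrees up to $w$ the functional
$\Lambda$ factors through a functional $\bar\Lambda$ on the space
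$$
V=\textstyle\bigwedge^j\bigl(\CC[x]/(P)\bigr).
$$

The exterior products of $1,x,\dots,x^{c-1}$ form a basis of $V$,
which we declare orthonormal. They correspond to Schur polynomials
$s_\lambda$ with $|\lambda|\leq p$. Let $v_0$ be the vector
corresponding to $1$. Multiplication by $\xi$ induces an operator $M$
on $V$. It is the extension, as a derivation, of multiplication by
$x+1$ on $\CC[x]/(P)$. Its eigenvalues are the sums of $j$ of the
roots $a_i$, so their real parts are at least $A_j$.

In the situation of (iii) we have $\bar\Lambda M=e\bar\Lambda$ and
$\bar\Lambda\neq0$. Thus $e$ is an eigenvalue, which proves (iii).

Step two: estimates. Set $L=w-p\geq n/4$. The class
$c_1(\QQ(-1))^{|\lambda|}$ is a sum of Schur classes of $\QQ(-1)$, one
of which is $s_\lambda$, and all of them are effective. Together with
the Khovanskii--Teissier inequality [15, Sec.~1.6] this gives
$$
0\leq\Lambda(\xi^Ls_\lambda)\leq\Lambda(\xi^{L+|\lambda|})\leq
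e^{L+p}.
$$
Consequently,
\begin{equation}\label{growth}
\|\bar\Lambda M^L\|\leq2^ce^{L+p}.
\end{equation}

By (\ref{gamma}) the companion matrix of $P$ has Frobenius norm at
most $c+d$. Make it triangular by a unitary change of basis. In the
induced basis of $V$ we get $M=M_0+M_1$, where $M_0$ is diagonal and
$M_1$ strictly lowers the sum of the indices of a basis vector.
Moreover, $\|M\|,\|M_1\|\leq c(c+d+1)\leq\Theta$. The sum of the
indices takes $p+1$ values, so the expansion of the resolvent in
powers of $M_1$ has at most $p+1$ terms (cf.~[10]). Therefore
\begin{equation}\label{resolvent}
\|(\zeta-M)^{-1}\|\leq\sum_{i=0}^p\Theta^in^{i+1}\leq\Theta^{2p+2}
\end{equation}
whenever $\zeta$ is at distance at least $1/n$ from the spectrum.

Let $R\leq\Theta$ be a real number such that $e\leq(1-\delta/2)R$ and
the line $\re\zeta=R$ is at distance at least $1/n$ from the spectrum.
Let $\Pi$ be the spectral projection for the eigenvalues to the right
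of this line. Integrate $\zeta^{-L}(\zeta-M)^{-1}$ over the boundary
of the region $\{\re\zeta\geq R,\ |\zeta|\leq2\Theta\}$. By
(\ref{resolvent}) we get $\|M^{-L}\Pi\|\leq\Theta^{2p+4}R^{-L}$.
Combining this with (\ref{growth}), we obtain
\begin{equation}\label{proj}
\|\bar\Lambda\Pi\|\leq\Theta^{3p+c+4}(e/R)^L\leq
\Theta^{3c^2}\exp(-\delta n/8)\leq\Theta^{-9c^2}.
\end{equation}

Step three. If (i) is false, take $R=A_j-1/n$. Then $\Pi$ is the
identity, and (\ref{proj}) contradicts the equality
$\bar\Lambda(v_0)=1$.

In (ii) take $R=A_j+g_j/2$. There is exactly one eigenvalue to the
left of the line, namely $a_1+\dots+a_j$. It is simple and real, so it
equals $A_j$. Hence $M-A_j=\Pi(M-A_j)$, and by (\ref{proj})
$$
|e-A_j|=|\bar\Lambda\Pi(M-A_j)v_0|\leq2\Theta^{1-9c^2}\leq\Theta^{-2}.
$$
Q.E.D. for Proposition 2.1.

\subsection{Comparing the slopes with the roots}

{\bf Proposition 2.2.} {\it For all $i$ we have
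$|\mu_i-\alpha_i|\leq30c^2\delta\alpha_i$.}\medskip

{\bf Proof.} Set $y_i=\alpha_i/\mu_i$, $\epsilon=\max|y_i-1|$ and
$\Delta_j=A_j-e_j$. Note that $\Delta_c=0$. By (\ref{sumprod}) and
(\ref{volume}),
$$
\sum\log\mu_i\leq\sum\log|a_i|\leq\sum\log\alpha_i+c\delta^2.
$$
Let $\psi(y)=y-1-\log y\geq0$. Summation by parts gives
\begin{equation}\label{abel}
\sum_i\psi(y_i)\leq c\delta^2+\sum_i(y_i-1)=c\delta^2+
\sum_{j<c}\frac{\Delta_j}{\mu_j}
\left(1-\frac{\mu_j}{\mu_{j+1}}\right).
\end{equation}
Only breaks contribute to the last sum. For a break $j<c$ the section
$\varphi^{(j)}$ defines a quotient bundle on a birational model of
$X$. Its degree is exactly $e_j$, because $\varphi^{(j)}$ does not
vanish on a divisor. By Proposition 2.1 (i),
$$
\Delta_j\leq\delta A_j\leq2\delta e_j\leq2c\delta\mu_j.
$$
So the right-hand side of (\ref{abel}) is at most $3c^2\delta$. It
follows that $\epsilon\leq1/2$, and therefore
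$\psi(y_i)\geq(y_i-1)^2/5$.

Now we estimate the terms again. If $g_j\geq8\delta A_j$, then
$\Delta_j\leq\Theta^{-2}\leq\delta^2$ by Proposition 2.1 (ii).
Otherwise
$$
\frac{\mu_j}{\mu_{j+1}}=\frac{\alpha_j}{\alpha_{j+1}}\cdot
\frac{y_{j+1}}{y_j}\geq(1-8c\delta)(1-2\epsilon),
$$
and the $j$-th term is at most $2c\delta(8c\delta+2\epsilon)$. Thus
$$
\epsilon^2/5\leq4c^2\delta\epsilon+18c^3\delta^2.
$$
This gives $\epsilon\leq25c^2\delta$, which implies the claim. Q.E.D.

\subsection{Gaps between the roots}

We regard a section of $\bigwedge^j\NN^*(e)$ as a section of the
pull-back of $\bigwedge^j\NN^*$ to $\widehat X\setminus\{0\}$ that is
homogeneous of degree $e$.\medskip

{\bf Lemma 2.1.} {\it Let $\varphi$ be a non-zero decomposable section
of $\bigwedge^j\NN^*(e)$ on $X$. Assume that it has multiplicity
$l\geq1$ at a general point of an irreducible subvariety $W\subset X$,
where $\dim W\geq n/2+c$. Then there is a non-zero decomposable
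section of $\bigwedge^j\NN^*(e-l)$ on a subvariety of dimension at
least $n/2$.}\medskip

{\bf Proof.} For a non-zero point $x$ of the cone over $W$ let
$\Phi(x,v)$, $v\in T_x\widehat X$, be the term of degree $l$ of the
Taylor expansion of $\varphi$. It is well defined and regular in
$(x,v)$, since the lower terms vanish. Its non-zero values are leading
coefficients of arcs in the cone over the Grassmannian, so they lie in
that cone. It is homogeneous of degree $e$ in $(x,v)$ and of degree
$l$ in $v$, hence of degree $e-l$ in $x$.

Choose $(x_0,q)$ with $\Phi(x_0,q)\neq0$. The condition
$q\in T_x\widehat X$ is the vanishing of a section of $\NN(-1)$. A
component of its zero set on $W$ through $[x_0]$ has codimension at
most $c$. On this component $\Phi(x,q)$ is the required section.
Q.E.D.\medskip

{\bf Proposition 2.3.} {\it Every gap $j$ is a break. The sheaf
$\QQ_j$ is locally free with the roots $a_1,\dots,a_j$, and
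$e_j=A_j$.}\medskip

{\bf Proof.} By Proposition 2.2 and the definition of a gap,
$\mu_j<\mu_{j+1}$ and $e_j\leq A_j+g_j/4$. By Proposition 2.1 (ii),
$|e_j-A_j|\leq\Theta^{-2}$.

Suppose that $\varphi^{(j)}$ has zeros. Lemma 2.1, applied to a
component of the zero set, gives a quotient bundle of degree at most
$e_j-1$ on a variety of dimension at least $n/2$. This contradicts
Proposition 2.1 (ii).

So $\QQ_j$ is a bundle, and its roots are $j$ of the numbers $a_i$.
Their sum $e_j$ is less than $A_j+g_j$, so they are the first $j$.
Q.E.D.

\subsection{Integrality of the roots}

{\bf Proposition 2.4.} {\it All the roots $a_i$ are integers.}\medskip

{\bf Proof.} Let $j_0<j_1$ be consecutive elements of the set
consisting of $0$, $c$ and the gaps. By Proposition 2.3 the bundle
$\BB=\ker(\QQ_{j_1}\to\QQ_{j_0})$ has the roots $a_i$,
$j_0<i\leq j_1$. If $\rk\BB=1$, its root is an integer.

Assume that $\rk\BB\geq2$. For $j_0<j<j_1$ we have $\alpha_j\leq D$
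and $g_j<120c^3\delta D$. So the real parts of the roots of $\BB$
differ by at most $120c^4\delta D<n/800$, and the imaginary parts are
at most $2\delta D$ in absolute value. Thus all these roots are within
distance $n/100$ of some integer $m$.

Set $s=\lfloor n/5\rfloor$ and $f(x)=\binom{x-m+s}{2s+1}$. For
$z=x-m$ we have
$$
|f(x)|\leq\frac{(s!)^2}{(2s+1)!}\,|z|\prod_{l=1}^s
\left(1+\frac{|z|^2}{l^2}\right)\leq4^{-s}\exp(\pi|z|).
$$
Suppose that $\BB$ has roots outside $\ZZ$. Let $P_0\in\ZZ[x]$ be the
monic polynomial having these roots as simple zeros, and no other
zeros. Let $\theta$ be one of them, occurring in $\BB$ with
multiplicity $\nu$. The polynomial $P_0(x)/(x-\theta)$ has algebraic
integers as coefficients. Apply Lemma 1.2 to the polynomials
$x^if(x)$, $0\leq i<c$, and discard the contributions of the integer
roots. We see that
$$
\beta(\theta)=\nu P_0'(\theta)f(\theta)
$$
is an algebraic integer. It is not zero, and its conjugates are among
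the numbers $\beta(\theta')$, where $P_0(\theta')=0$. But by
(\ref{small}) all of them have absolute value at most
$$
c\,n^c\,4^{-s}\exp(\pi n/100)<1.
$$
This is impossible. Q.E.D.\medskip

From now on $a_i=\alpha_i$, so that $1\leq a_1\leq\dots\leq a_c$.

\section{Lines with a high order of contact}

\subsection{The contact loci}

Let $I_X$ be the homogeneous ideal of $X$. For $q\in\CC^{N+1}$ and
$v\geq0$ set
$$
T_v(q)=\{[x]\in X\ |\ g(x+tq)\equiv0\bmod t^{v+1}\
\mbox{for all }g\in I_X\}.
$$
We give these closed sets the reduced structure. Clearly $T_0(q)=X$.

For $[x]\in T_{v-1}(q)$ the coefficient of $t^v$ in $g(x+tq)$ depends
only on the class of $g$ in the conormal space at $x$. If $g$ is a
form of degree $e$, this coefficient has degree $e-v$ in $x$ and
degree $v$ in $q$. So we obtain a section
$$
\tau_v\in H^0(T_{v-1}(q),\NN(-v)),
$$
which is regular in $(x,q)$ and has the zero set $T_v(q)$.

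Fix a regular system $F_1,\dots,F_r$, with $Y$ and $\GG$ as in
Sec.~1.3, and let $q\in\widehat Y$. Then $F_i(x+tq)$ has degree less
than $\mu_i$ in $t$. Therefore $\tau_v$ is a section of $\NN_v(-v)$,
where
$$
\NN_v=\ker\Bigl(\NN\to
\bigoplus_{i\leq r,\ \mu_i\leq v}\OO_X(\mu_i)\Bigr).
$$

{\bf Lemma 3.1.} {\it Let $0\leq u\leq n/(8c)$, and assume that all
roots of $\GG$ are greater than $u$. Then for every $q\in\widehat Y$
the set $T_u(q)$ is non-empty and connected. Each of its components
has codimension at most $\sum_{v=1}^u\rk\NN_v\leq uc$ in $X$.}\medskip

{\bf Proof.} The bound on the codimension follows by induction from
Krull's theorem. For $v\leq u$ all roots of $\NN_v(-v)$ are positive,
so its top Chern class is a positive multiple of a power of $h$. Hence
$\tau_v$ has a zero on every component of $T_{v-1}(q)$. Any two
components of $T_u(q)$ have dimension at least $7n/8$, so they meet in
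$\PP^N$. Q.E.D.

\subsection{Lines through a general point}

Denote by $\JJ_u(\cdot)$ the scheme of jets modulo $t^{u+1}$. Let
$C\subset\JJ_u\widehat Y$ be a closed subset defined by finitely many
conditions of the form ``a given homogeneous ideal vanishes along the
jet modulo $t^l$'', where $l\leq u+1$. Assume that all jets in $C$ are
centered on $\widehat X$. For $q\in\widehat Y$ set
\begin{align*}
\Sigma(q)&=\{x\in\CC^{N+1}\setminus\{0\}\ |\
x+tq\in\widehat Y\ \mbox{for all }t\},\\
C(q)&=\{x\in\Sigma(q)\ |\ \gamma_x\in C\},
\end{align*}
where $\gamma_x$ is the jet of $x+tq$. Set
$\sigma=\mu_1+\dots+\mu_r$.\medskip

{\bf Lemma 3.2.} {\it Let $q\in\widehat Y$ be general, and let
$\widehat W$ be a component of $C(q)$ of dimension $\omega>c+1$. Then
for a general point $x\in\widehat W$}
$$
\omega=N+1-\sigma-\codim_{\gamma_x}(C,\JJ_u\widehat Y).
$$

{\bf Proof.} The set $\Sigma(q)$ is given by $\sigma$ equations, and
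$\JJ_u\widehat Y$ is smooth at $\gamma_x$. So $\omega$ is not less
than the right-hand side.

Let us prove the opposite inequality. Since $q$ and $x$ are general,
the reduced set $\{(x',q')\ |\ x'\in C(q')\}$ has a smooth irreducible
open subset $U\ni(x,q)$ which is smooth over $\widehat Y$ of relative
dimension $\omega$. The cone over $\Sing Y$ with the vertex $[q]$ has
dimension at most $c$. Hence the line $\ell\subset Y$ through $[x]$
and $[q]$ misses $\Sing Y$. The Jacobian matrix of $F_1,\dots,F_r$
defines a surjection
$$
\OO_\ell(1)^{N+1}\to\textstyle\bigoplus\OO_\ell(\mu_i),
$$
whose kernel $\KK$ is a bundle of degree $N+1-\sigma$.

A tangent vector $(\dot x,\dot q)$ to $U$ gives a section
$\dot x+t\dot q$ of $\KK$. The values $\dot q$ of these sections at
$t=\infty$ fill the fiber $T_q\widehat Y$. If $\dot q=0$, then the
constant vector $\dot x$ is a section of $\KK(-1)$. Take $\omega$
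independent vectors of the latter kind, and add sections so as to get
a basis of the fiber at $t=\infty$. This gives an injection of sheaves
of equal rank
$$
\OO_\ell(1)^{\omega}\oplus\OO_\ell^{N+1-r-\omega}\to\KK,
$$
whose cokernel has length $N+1-\sigma-\omega$. Consequently, the
submodule generated by all the sections $\dot x+t\dot q$ in
$$
T_{\gamma_x}\JJ_u\widehat Y=\KK\otimes\CC[t]/(t^{u+1})
$$
has codimension at most $N+1-\sigma-\omega$.

This submodule is the image of the differential, at the constant jet
$(x,q)$, of the morphism
$$
\JJ_uU\to\JJ_u\widehat Y,\qquad (x(t),q(t))\mapsto x(t)+tq(t).
$$
The image of this morphism lies in $C$. Indeed, if $g$ belongs to one
of the ideals defining $C$, then $g(x'+tq')$ is divisible by the
prescribed power of $t$ in the ring $\OO(U)[t]$. As $\JJ_uU$ is smooth
and irreducible, $C$ has codimension at most $N+1-\sigma-\omega$ at
$\gamma_x$. Q.E.D.\medskip

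We also need a local fact about jets.\medskip

{\bf Lemma 3.3.} {\it Let $I$ be an ideal sheaf on a smooth variety
$V$ and $J\geq1$ an integer. Let $C_l\subset\JJ_{2J-1}V$ be the set of
jets along which $I$ vanishes modulo $t^l$. Let $\gamma\in C_{2J}$ be
centered at a point where $I$ has multiplicity less than $J$. Then
$\dim_\gamma C_{2J}<\dim_\gamma C_J$.}\medskip

{\bf Proof.} Otherwise some component $C'\ni\gamma$ of $C_J$ is
contained in $C_{2J}$. Take a general jet in $C'$ and extend it to an
arc $\gamma'$. This jet lies on no other component of $C_J$, and the
multiplicity of $I$ at its center is less than $J$. In local
coordinates set, for $s\geq0$,
$$
f(s)=\min_{g,\beta}\bigl(\mathop{\rm ord}\nolimits_t
\partial^{\beta}g(\gamma'(t))+s|\beta|\bigr),
$$
where $g$ runs over generators of $I$ and $\beta$ over multi-indices.
By Taylor's formula, for $s\geq1$ this is the least order of $I$ along
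an arc congruent to $\gamma'$ modulo $t^s$. In particular, $f(1)<J$
and $f(2J)\geq2J$. The function $f$ is concave and $f(0)\geq0$, so
$f(s)\leq f(s-1)+f(1)$. Thus the least $s$ with $f(s)\geq J$ satisfies
$f(s)<2J$.

The jets congruent to $\gamma'$ modulo $t^s$ form an irreducible
subset of $C_J$. It contains our general jet, so it lies in $C'$. But
it is not contained in $C_{2J}$. A contradiction. Q.E.D.

\subsection{Equations of small degree}

{\bf Definition 3.1.} An index $r_0$ is {\it settled} if $r_0=0$, or
if $r_0$ is a good break and $\mu_i=a_i$ for all $i\leq r_0$.\medskip

{\bf Proposition 3.1.} {\it Let $r_0<c$ be settled, $u<a_{r_0+1}$ and
$u\leq n/(8c)$. Then there is a regular system of length
$\sharp\{i\ |\ a_i\leq u\}$.}\medskip

{\bf Proof.} Assume that $F_1,\dots,F_r$ have been constructed and
$m=a_{r+1}\leq u$. Then $r<r_0$ and $m=\mu_{r+1}$, so we have the
sequence (\ref{seq}). The roots of $\GG$ are $a_{r+1},\dots,a_c$.
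Since $m<a_{r_0+1}$, all roots of $\GG^+$ are greater than $m$.

By Lemma 3.1 the set $T_{m-1}(q)$ is non-empty and connected for all
$q\in\widehat Y$. On this set $\tau_m$ is a section of $\GG(-m)$. For
a homomorphism $\chi\colon\GG\to\OO_X(m)$, the function $\chi(\tau_m)$
on $T_{m-1}(q)$ is therefore a constant $f_\chi(q)$.

The graph of $f_\chi$ is the image of the closed set
$\{([x],q)\ |\ [x]\in T_{m-1}(q)\}\subset X\times\widehat Y$. So it is
closed, and maps properly and bijectively onto the normal variety
$\widehat Y$. Hence $f_\chi$ is regular. It is homogeneous of degree
$m$, so it is the restriction of a form. It vanishes on $\widehat X$,
because for a non-zero $q\in\widehat X$ we may compute it at $x=q$,
where $\tau_m=0$.

We claim that $f_\chi\neq0$ for some $\chi$. If not, then by
(\ref{seq}) $\tau_m$ is always a section of $\GG^+(-m)$, a bundle with
positive roots. So $T_m(q)$ is non-empty, and the cone over any of its
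components has dimension at least
$$
n+1-\sum_{v=1}^{m-1}\rk\NN_v-\rk\GG^+=
n+1-(\sigma-r)-(m-1)\rk\GG-\rk\GG^+.
$$
All degrees $\mu_1,\dots,\mu_r$ are at most $m$, so the punctured cone
over $T_m(q)$ is the set $C(q)$ for
$C=\JJ_m\widehat X\subset\JJ_m\widehat Y$. By Lemma 3.2, for general
$q$ the same dimension equals
$$
N+1-\sigma-(m+1)\rk\GG=n+1-(\sigma-r)-m\rk\GG.
$$
This is impossible, since $\rk\GG^+<\rk\GG$.

Thus there is a form $F$ of degree $m$ vanishing on $X$ but not on
$Y$. Its leading term along $X$ in $Y$ is a non-zero section of
$\Sym^s\GG^*(m)$ for some $s\geq1$. The least slope of $\GG$ is $m$,
so $s=1$ by Theorem B (i). The non-zero map
$dF\colon\GG\to\OO_X(m)$ vanishes on $\GG^+$, and by (\ref{seq}) it is
surjective. So $F$ extends the regular system. Q.E.D.

\subsection{Excluding singularities of a quotient}

{\bf Proposition 3.2.} {\it Let $r_0$ be settled, and let $j$ be a
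break such that $r_0<j<c$,
$$
e_j\leq A_j\qquad\mbox{and}\qquad a_j\leq\min\{D,\,2a_{r_0+1}\}.
$$
Then $\QQ_j$ is locally free.}\medskip

{\bf Proof.} Write $\varphi=\varphi^{(j)}$ and $e=e_j$. Assume that
the zero scheme $Z$ of $\varphi$ is non-empty. Set
$$
J=\lfloor\delta A_j\rfloor+1,\qquad u=2J-1.
$$
Since $e-J<(1-\delta)A_j$, Proposition 2.1 (i) gives the following.
\begin{quote}
$(*)$ For $l\geq J$ there is no non-zero decomposable section of
$\bigwedge^j\NN^*(e-l)$ on a subvariety of dimension at least $n/2$.
\end{quote}
If $J=1$, this contradicts Lemma 2.1, applied to a component of $Z$.
So $J\geq2$, and then $J\leq2\delta A_j\leq2c\delta a_j$. By our
assumptions and (\ref{small}),
$$
u<8c\delta a_{r_0+1}<a_{r_0+1},\qquad
J\leq2c\delta D=\frac{2n}{10^5c^3}.
$$

Step one: forcing $\varphi$ to vanish along lines. Take the regular
system given by Proposition 3.1. Its degrees are at most $u$, and all
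roots of $\GG$ are greater than $u$. Let $q\in\widehat Y$ be general.
Let $I_Z\supset I_X$ be the homogeneous ideal of $Z$ in $\PP^N$. For
$0\leq l\leq2J$ set
$$
S_l=\{[x]\in T_u(q)\ |\ g(x+tq)\equiv0\bmod t^l\
\mbox{for all }g\in I_Z\}.
$$

For $[x]\in T_u(q)$ the jet of $x+tq$ modulo $t^{u+1}$ lies in
$\widehat X$, so $\varphi$ can be restricted to it. For $l\leq u$ and
$[x]\in S_l$ the coefficient of $t^l$ in this restriction does not
depend on a trivialization, and it is homogeneous of degree $e-l$ in
$x$. We get a section
$$
\varphi_l\in H^0\Bigl(S_l,\textstyle\bigwedge^j\NN^*(e-l)\Bigr)
$$
with the zero set $S_{l+1}$. It is decomposable, because the jet
extends to an arc in $\widehat X$. By induction, every component of
$S_l$ has dimension at least
$$
n-uc-l\bigl(j(c-j)+1\bigr)\geq n-2Jc^2\geq n/2+c.
$$

The set $S_0=T_u(q)$ is non-empty by Lemma 3.1. The set
$S_1=S_0\cap Z$ is non-empty since $\dim S_0+\dim Z\geq N$. Let
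$1\leq l\leq u$ and $S_l\neq\emptyset$. If $\varphi_l$ had no zeros,
Proposition 2.1 (iii) would give $e-l\geq A_j$, contrary to the
assumption $e\leq A_j$. So all the sets $S_l$ are non-empty.

Step two: finding a non-zero coefficient. Let $W$ be a component of
$S_J$. By Lemma 2.1 and $(*)$, the multiplicity of $\varphi$ at a
general point of $W$ is less than $J$. We claim that
$W\not\subset S_{2J}$.

Let $C_l\subset\JJ_u\widehat X\subset\JJ_u\widehat Y$ be the set of
jets along which $I_Z$ vanishes modulo $t^l$. The equations of $Y$
have degree at most $u$, so $C_l(q)$ is the punctured cone over $S_l$.
If $W\subset S_{2J}$, then the cone over $W$ is a component of both
$C_J(q)$ and $C_{2J}(q)$. By Lemma 3.2 the sets $C_J$ and $C_{2J}$
have the same dimension at $\gamma_x$ for a general point $x$ of this
cone. This contradicts Lemma 3.3 and proves the claim.

So there is an $l$ with $J\leq l\leq u$ such that $W\subset S_l$ and
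$W\not\subset S_{l+1}$. The section $\varphi_l|_W$ is not zero, which
contradicts $(*)$. Q.E.D. for Proposition 3.2.

\subsection{End of the proof}

It remains to show that for every settled index $r_0<c$ there is a
greater settled index. Let $j$ be the least break such that $j>r_0$
and $e_j\leq A_j$. It exists, because $e_c=A_c$.

First we check that $\QQ_j$ is locally free. This is clear if $j=c$,
and follows from Proposition 2.3 if $j$ is a gap. In the remaining
case $a_j\leq D$ by the assumption of Theorem 3. By Proposition 2.3
and the choice of $j$, there are no gaps strictly between $r_0$ and
$j$. Hence
$$
a_j\leq(1+120c^3\delta)^ca_{r_0+1}\leq2a_{r_0+1},
$$
and Proposition 3.2 applies.

The roots of $\QQ_j$ are $j$ of the integers $a_i$, with the sum
$e_j\leq A_j$. So they are $a_1,\dots,a_j$, and $e_j=A_j$. The bundle
$$
\BB=\ker(\QQ_j\to\QQ_{r_0})
$$
has the roots $a_i$ and the slopes $\mu_i$, where $r_0<i\leq j$.

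The difference $e_i-A_i$ is zero for $i=r_0$ and $i=j$, and it is
positive at every break strictly between them. Between consecutive
breaks $e_i$ is linear in $i$, while $A_i$ is convex. Therefore
$e_i\geq A_i$ for $r_0\leq i\leq j$. By Theorem B (ii) and summation
by parts,
$$
0\geq\sum_{r_0<i\leq j}(a_i^2-\mu_i^2)=
\sum_{r_0<i<j}(e_i-A_i)(a_{i+1}-a_i+\mu_{i+1}-\mu_i).
$$
All terms on the right are non-negative, and a break would give a
positive one. So there are no breaks strictly between $r_0$ and $j$,
that is, $\BB$ is semistable of some slope $m$.

The roots of $\BB$ are real with the mean value $m$, and the mean
value of their squares is at most $m^2$. So they are all equal to $m$.
By Theorem B (iii), $\BB\cong\OO_X(m)^{j-r_0}$. Thus $j$ is settled.

Starting from $r_0=0$, we conclude that $c$ is settled and, in
particular, good. By Theorem 2, $X$ is a complete intersection. This
proves Theorem 3 and hence Theorem 1. Q.E.D.

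\section*{References}

{\small
\noindent 1. Barth W., Transplanting cohomology classes in
complex-projective space. Amer. J. Math. {\bf 92} (1970), 951-967.
\smallskip

\noindent 2. Barth W., Submanifolds of low codimension in projective
space. Proc. Int. Congress of Mathematicians (Vancouver, 1974), vol.
1, 409-413.\smallskip

\noindent 3. Bertram A., Ein L. and Lazarsfeld R., Vanishing theorems,
a theorem of Severi, and the equations defining projective varieties.
J. Amer. Math. Soc. {\bf 4} (1991), 587-602.\smallskip

\noindent 4. Ein L., Lazarsfeld R. and Musta\c t\u a M., Contact loci
in arc spaces. Compos. Math. {\bf 140} (2004), 1229-1244.\smallskip

\noindent 5. Erman D., Sam S. and Snowden A., Strength and
Hartshorne's conjecture in high degree. Math. Z. {\bf 297} (2021),
1467-1471.\smallskip

\noindent 6. Faltings G., Ein Kriterium f\"ur vollst\"andige
Durchschnitte. Invent. Math. {\bf 62} (1981), 393-401.\smallskip

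\noindent 7. Fedorov T., On projective varieties of degree less than
their dimension. Preprint, 2026, arXiv:2612.15357.\smallskip

\noindent 8. Hartshorne R., Cohomological dimension of algebraic
varieties. Ann. of Math. {\bf 88} (1968), 403-450.\smallskip

\noindent 9. Hartshorne R., Varieties of small codimension in
projective space. Bull. Amer. Math. Soc. {\bf 80} (1974), 1017-1032.
\smallskip

\noindent 10. Henrici P., Bounds for iterates, inverses, spectral
variation and fields of values of non-normal matrices. Numer. Math.
{\bf 4} (1962), 24-40.\smallskip

\noindent 11. Holme A. and Schneider M., A computer aided approach to
codimension 2 subvarieties of $\PP_n$, $n\geq6$. J. Reine Angew. Math.
{\bf 357} (1985), 205-220.\smallskip

\noindent 12. Huybrechts D. and Lehn M., The geometry of moduli spaces
of sheaves. Second edition. Cambridge University Press, 2010.
\smallskip

\noindent 13. Ionescu P. and Russo F., Manifolds covered by lines and
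the Hartshorne conjecture for quadratic manifolds. Amer. J. Math.
{\bf 135} (2013), 349-360.\smallskip

\noindent 14. Larsen M.E., On the topology of complex projective
manifolds. Invent. Math. {\bf 19} (1973), 251-260.\smallskip

\noindent 15. Lazarsfeld R., Positivity in algebraic geometry I, II.
Springer, 2004.\smallskip

\noindent 16. Mather J., Generic projections. Ann. of Math. {\bf 98}
(1973), 226-245.\smallskip

\noindent 17. Ran Z., On projective varieties of codimension 2.
Invent. Math. {\bf 73} (1983), 333-336.\smallskip

\noindent 18. Ran Z., The (dimension $+2$)-secant lemma. Invent. Math.
{\bf 106} (1991), 65-71.\smallskip

\noindent 19. Schoenberg I.J., On the zeros of the generating
functions of multiply positive sequences and functions. Ann. of Math.
{\bf 62} (1955), 447-471.\smallskip

\noindent 20. Simpson C., Higgs bundles and local systems. Publ. Math.
IH\'ES {\bf 75} (1992), 5-95.\smallskip

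\noindent 21. Tur\'an P., On a new method of analysis and its
applications. Wiley, 1984.\smallskip

\noindent 22. Uhlenbeck K. and Yau S.-T., On the existence of
Hermitian-Yang-Mills connections in stable vector bundles. Comm. Pure
Appl. Math. {\bf 39} (1986), S257-S293.\smallskip

\noindent 23. Vaaler J. and Voloch J.F., The least nonsplit prime in
Galois extensions of $\mathbb Q$. J. Number Theory {\bf 85} (2000),
320-335.
}

\end{document}
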